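\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}\par\smallskip}

\title{\normalsize\bf ON LOCALLY GRADED GROUPS IN WHICH\\ THE VALUES OF AN ARBITRARY WORD ARE ENGEL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $w$ be any group-word. We show that if the values of $w$ in a locally graded group $G$ are $n$-Engel, then $w(G)$ is locally nilpotent. The residually finite case was conjectured by Bastos, Shumyatsky, Tortora and Tota. More generally, in a locally graded group satisfying a law, every bounded left Engel element belongs to the Hirsch-Plotkin radical.
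\end{abstract}

\section{Introduction}

Given a group-word $w$ and a group $G$, we write $w(G)$ for the verbal subgroup, which is generated by the values that $w$ takes in $G$. A commutator in pairwise distinct variables, with any arrangement of brackets, is called a {\it multilinear commutator}. By a {\it law} we always mean an identity $u\equiv1$ in which $u$ is a non-trivial element of a free group.

Put $[x,_0y]=x$ and $[x,_{n+1}y]=[[x,_ny],y]$. We call $a\in G$ a (left) Engel element if for each $g\in G$ some $[g,_na]$ is trivial, and $n$-Engel if $[g,_na]=1$ for all $g\in G$. Elements that are $n$-Engel for some $n$ are called bounded Engel elements. A group is locally graded when each of its non-trivial finitely generated subgroups has a non-trivial finite quotient.

Wilson \cite{w} used Zelmanov's work on the restricted Burnside problem \cite{ze1,ze2} to show that residually finite $n$-Engel groups are locally nilpotent, and Kim and Rhemtulla \cite{kr} carried this over to locally graded groups. Shumyatsky \cite{shu0,shu2} obtained an analogue of Wilson's theorem for the lower central words. These results led Bastos, Shumyatsky, Tortora and Tota \cite{BSTT} to conjecture that $w(G)$ is locally nilpotent whenever $G$ is residually finite and all $w$-values are $n$-Engel. They confirmed this for powers of multilinear commutators and for non-commutator words. In \cite{STT}, Shumyatsky, Tortora and Tota treated powers of multilinear commutators in locally graded groups and left open the case of arbitrary words. We settle both questions.

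\begin{thm}\label{main}
Let $w$ be any group-word and $n$ a positive integer. In a locally graded group $G$ whose $w$-values are all $n$-Engel, the subgroup $w(G)$ is locally nilpotent.
\end{thm}

The word matters only through the law $[y,_nw]\equiv1$, and any other law would do as well.

\begin{thm}\label{law}
For every non-trivial word $u$ and all $d,n\geq1$ there is a number $c=c(d,n,u)$ with the following property. In a locally graded group satisfying $u\equiv1$, any $d$ elements that are $n$-Engel generate a nilpotent subgroup of class at most $c$. In particular, the bounded Engel elements of such a group lie in its Hirsch-Plotkin radical.
\end{thm}

\begin{cor}\label{var}
For every word $w$ and every $n\geq1$, the groups $G$ with $n$-Engel $w$-values and locally nilpotent $w(G)$ form a variety.
\end{cor}

The closest earlier results for groups with a law concern commutator-closed sets of bounded Engel elements \cite{BMTT} and right Engel elements \cite{STT3}. Corollary \ref{var} was known for powers of multilinear commutators \cite{STT2}.

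All of these rest on Zelmanov's theorem \cite{ze3} that a finitely generated Lie algebra with a polynomial identity is nilpotent if every commutator in the generators is ad-nilpotent. Our hypothesis gives ad-nilpotency of the generators only, so we argue differently. The main step is to show that a just infinite pro-$p$ group with a law is soluble. For this we pass to a minimal variety of representations of Lie algebras on which the group acts, and compare dimensions of spaces of multilinear polynomials. Zelmanov's theorem is not used, so the argument also gives another proof of the positive solution of the restricted Burnside problem for prime-power exponents.

We do not know whether the law can be omitted from Theorem \ref{law}.

\section{The proof}

Throughout, $p$ is a prime and $K$ is the algebraic closure of $\Fp$. Algebras are associative $K$-algebras with $1$. For a subspace $W$ of an algebra, $W^n$ is the span of all products of $n$ elements of $W$, and $W^{\leq n}=K+W+\dots+W^n$. In pro-$p$ groups, commutator and power subgroups are taken to be closed. A pro-$p$ group is {\it just infinite} if it is infinite and its non-trivial closed normal subgroups are open, and {\it hereditarily} so if all its open subgroups are just infinite. Such groups are topologically finitely generated.

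We begin with the known facts that will be needed.

\begin{lem}\label{known} The following hold.
\begin{enumerate}
\item[$(i)$] A group generated by finitely many Engel elements is nilpotent if it is soluble or satisfies the maximal condition. {\rm\cite[12.3.3, 12.3.7]{Rob}}
\item[$(ii)$] If $b$ is an Engel element and $Q$ a finitely generated subgroup, then $Q^{\langle b\rangle}$ is finitely generated. {\rm\cite[Corollary 2]{BSTT}}
\item[$(iii)$] A finitely generated linear group with a law is virtually soluble {\rm\cite{tits}}. The same is true for finitely generated groups of units of PI-algebras, since a finitely generated PI-algebra embeds, modulo a nilpotent ideal, in a finite product of matrix algebras over fields. {\rm\cite{braun,rowen}}
\item[$(iv)$] A finitely generated pro-$p$ group $N$ with $N'\leq N^{p^2}$ is linear over $\mathbb Q_p$. {\rm\cite[Theorems 3.8 and 7.19]{DDMS}}
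\item[$(v)$] A just infinite pro-$p$ group either is a branch group or has an open subgroup that is a finite direct power of a hereditarily just infinite group {\rm\cite[Theorem 3]{gri}, \cite{w2}}. Branch groups satisfy no law. {\rm\cite{abert}}
\item[$(vi)$] Let $R$ be a prime ring with extended centroid $C$. Then $C$ is a field, $RC$ is prime, and each $c\in C$ satisfies $cI\subseteq R$ for some non-zero ideal $I$ of $R$. Derivations of $R$ extend to $RC$ and preserve $C$. If $a_i,b_i\in RC$ and $\sum a_irb_i=0$ for all $r\in R$, then $\sum a_i\otimes b_i=0$ in $RC\otimes_CRC$. {\rm\cite[Chapter 2]{BMM}}
\end{enumerate}
\end{lem}

The next estimate is due to Grishkov \cite{gris} and Razmyslov \cite{raz}; see also \cite{pet}. We recall the short proof.

\begin{lem}\label{entire}
Let $L$ be a Lie subalgebra of an algebra, and suppose that a non-zero multilinear associative polynomial $f$ vanishes on $L$. There are numbers $q_n$, with $(q_n/n!)^{1/n}\to0$, such that for any $x_1,\dots,x_n\in L$ the products $x_{\sigma1}\cdots x_{\sigma n}$, $\sigma\in S_n$, span a space of dimension at most $q_n$.
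\end{lem}

\begin{proof}
Call a word in distinct ordered letters regular if it begins with its largest letter. Call it $k$-decomposable if it has a subword $v_1\cdots v_k$, where the $v_i$ are regular and their first letters decrease. For $k=\deg f$, substitute in $f$ the left-normed commutators of the words $v_i$. This expresses a $k$-decomposable word through lexicographically smaller ones.

Let $F_k$ be the exponential generating function of the regular words that are not $k$-decomposable, so that $F_1=0$. Every word is uniquely a product of regular words with increasing first letters. If a regular word is written as its first letter followed by such a product, and one of the factors is $k$-decomposable, then the word is $(k+1)$-decomposable. Hence $F_{k+1}'\leq\exp F_k$ coefficientwise, and all $F_k$ are entire. We may define $q_n$ by $\sum q_nz^n/n!=\exp F_{\deg f}(z)$.
\end{proof}

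Let $R$ be an algebra and $W$ a vector space. A {\it test function} for linear maps $\alpha_1,\dots,\alpha_N\colon W\to R$ is a function on $S_N$ of the form
$$\sigma\mapsto\varphi\big(\alpha_1(y_{\sigma1})r_1\cdots\alpha_N(y_{\sigma N})r_N\big),$$
where $y_s\in W$, $r_s\in R$ and $\varphi$ is a linear form on $R$. We call a family $\cA$ of linear maps $W\to R$ {\it thin} if, for some $n$, the test functions for its members do not span all functions on $S_n$. Equivalently, there is a non-zero $\xi=\sum c_\sigma\sigma\in KS_n$, called an {\it identity} of $\cA$, such that
$$\sum_\sigma c_\sigma\,\alpha_1(y_{\sigma1})r_1\cdots\alpha_n(y_{\sigma n})r_n=0$$
for all $\alpha_s\in\cA$, $y_s\in W$ and $r_s\in R$. This is a relative form of the sparse identities of \cite{raz}. A family stays thin if we take its span, multiply its members by elements of $R$, or precompose them with one fixed linear map.

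\begin{rem}\label{dil}
We will use Latyshev's counting argument {\rm\cite{lat}}. After renaming the $y_s$, we may assume that $\xi$ involves the order-reversing permutation. Suppose that $\xi$ can be applied in any $n$ out of $N$ positions. By lexicographic induction, each of the $N!$ arrangements is then a combination of those without a decreasing subsequence of length $n$, with coefficients depending only on $\xi$. By Dilworth's theorem, the latter form a set $\Sigma_N$ of size at most $n^{2N}$.
\end{rem}

\begin{lem}\label{mixed}
Let $\cA$ be thin. There is a constant $b$ such that, for all $h\leq N$, the test functions for which at least $h$ of $\alpha_1,\dots,\alpha_N$ belong to $\cA$ lie in a space of dimension at most $b^NN!/h!$ that is invariant under left and right translations. Moreover, the span of finitely many thin families is thin.
\end{lem}

\begin{proof}
By Remark \ref{dil}, the test functions of $\cA$ on $S_h$ span a left-invariant space of dimension at most $n^{2h}$. So they lie in the space $\cB$ of matrix coefficients of a representation of that degree. The space $\cB$ is invariant on both sides and has dimension at most $n^{4h}$.

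For a set $I$ of $h$ positions, consider the functions $\Phi$ on $S_N$ such that, for each $\sigma$, the function $\gamma\mapsto\Phi(\sigma\gamma)$ on ${\rm Sym}(I)$ belongs to $\cB$. They form a space of dimension at most $n^{4h}N!/h!$. Translations permute these spaces, and their sum is as required, with $b=2n^4$.

For a union of two thin families, at least half of the factors come from one of them. Since $b^N/\lceil N/2\rceil!\to0$, the union is thin.
\end{proof}

\begin{lem}\label{three}
Consider a set of pairs $(B_1,B_2)$ of bilinear maps $W\times W\to R$. Suppose that each of the three families
$$B_1(\,\cdot\,,v),\qquad B_2(v,\,\cdot\,),\qquad B_1+B_2\colon W\otimes W\to R$$
is thin, where the pair and $v\in W$ vary. Then the family $B_2(\,\cdot\,,v)$ is thin.
\end{lem}

\begin{proof}
By Lemma \ref{mixed} it suffices to treat the maps $B(\,\cdot\,,v)$, where $B=B_1+B_2$. For large even $N$, consider all functions
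$$\Phi(\sigma,\tau)=\varphi\big(B^{(1)}(y_{\sigma1},v_{\tau1})r_1\cdots B^{(N)}(y_{\sigma N},v_{\tau N})r_N\big),$$
with each $B^{(s)}$ of this form. Expanding the product and applying Lemma \ref{mixed}, we get $\Phi=\Phi_1+\Phi_2$, where all $\Phi_1(\,\cdot\,,\tau)$ and $\Phi_2(\sigma,\,\cdot\,)$ lie in a translation-invariant space $\cE$ of dimension at most $b^NN!/(N/2)!$. Since the third family is thin, all functions $\sigma\mapsto\Phi(\gamma\sigma,\pi\sigma)$ lie in a space $\cB$ of dimension at most $b^N$. Neither space depends on $\Phi$. Choose $\sigma_i\in S_N$ and a basis $g_i$ of $\cB$ with $g=\sum g(\sigma_i)g_i$ for all $g\in\cB$.

Let $\xi=\sum c_\gamma\gamma$ annihilate $\cE$, and put $\Psi(\sigma,\tau)=\sum c_\gamma\Phi(\gamma\sigma,\tau)$. The contribution of $\Phi_1$ vanishes, so $\Psi(\sigma,\,\cdot\,)\in\cE$. Also $\Psi(\sigma,\pi\sigma)=\sum g_i(\sigma)\Psi(\sigma_i,\pi\sigma_i)$ for all $\sigma$ and $\pi$. In particular,
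$$\Psi(\sigma,1)=\sum_ig_i(\sigma)\Psi(\sigma_i,\sigma^{-1}\sigma_i).$$
Thus $\Psi(\,\cdot\,,1)$ lies in the span $\cE'$ of the functions $\sigma\mapsto g_i(\sigma)e(\sigma^{-1}\sigma_i)$, $e\in\cE$. If $\eta$ annihilates $\cE'$, then $\xi\eta$ annihilates every $\Phi(\,\cdot\,,1)$.

We have $\dim\cE'\leq b^N\dim\cE$. Hence for large $N$ the annihilators of $\cE$ and $\cE'$ both have dimension greater than $N!/2$. The coefficient of $1$ in $\xi\eta$ is a non-degenerate bilinear form on $KS_N$, so we can choose $\xi,\eta$ with $\xi\eta\neq0$.
\end{proof}

Let $H$ be a group, $X$ the free right $KH$-module on $x_1,x_2,\dots$, and $\xi=\sum c_\sigma\sigma\in KS_n$. A {\it consequence} of $\xi$ is a tensor over $K$ of the form
$$\sum_\sigma c_\sigma\,\theta_0\otimes v_{\sigma1}h_1\otimes\theta_1\otimes\dots\otimes v_{\sigma n}h_n\otimes\theta_n,$$
where $v_s\in X$, $h_s\in H$ and the $\theta_s$ are possibly empty tensor products of elements of $X$. Let $I(\xi)$ be the span of all consequences. It is stable under module endomorphisms of $X$, under the action of $H$ in a single position, and under insertion of factors. The following exchange argument is in the spirit of Razmyslov's treatment of Capelli identities \cite{raz}.

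\begin{lem}\label{exchange}
Let $H$ be a finitely generated group with a law and let $\xi\neq0$. There are $e\geq1$ and a normal subgroup $H_0$, with $H/H_0$ virtually soluble, such that
$$x_1(t_1-1)\otimes\dots\otimes x_e(t_e-1)\in I(\xi)\quad\text{for all }t_1,\dots,t_e\in H_0.$$
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. We may assume that $\xi$ involves the identity permutation. The terms of $\xi$ fixing $1$ then give a non-zero $\zeta\in KS_{n-1}$. Put $M=1+N(n-1)$, split $x_2,\dots,x_M$ into $N$ blocks of length $n-1$, and let $\zeta_i$ be the tensor obtained by applying $\zeta$ to the $i$-th block. Take $h_1,\dots,h_N\in H$, put $h_i=1$ for $i>N$, and write
$$\langle\sigma,\tau\rangle=x_{\sigma1}h_{\tau1}\otimes\dots\otimes x_{\sigma M}h_{\tau M}\qquad(\sigma,\tau\in S_M).$$

We work modulo $I(\xi)$ and apply Remark \ref{dil} twice. Permuting whole factors, we reduce to $\tau\in\Sigma_M$. Then, permuting the $x_i$ with the $h_i$ kept in place, we reduce to $\sigma\in\Sigma_M$. So the tensors $\langle\sigma,\tau\rangle$ are spanned by at most $n^{4M}$ of them.

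For $\pi\in S_N$, consider $x_1h_{\pi1}\cdots h_{\pi N}\otimes\zeta_1\otimes\dots\otimes\zeta_N$. Apply $\xi$ to $x_1h_{\pi1}$ and the first block, keeping $h_{\pi2}\cdots h_{\pi N}$ in the first position. In each resulting term, $x_1h_{\pi1}$ has moved into the first block, and the first factor is some $x_ih_{\pi2}\cdots h_{\pi N}$. Repeat this with $x_ih_{\pi2}$ and the second block, and so on. We end with a combination of the $\langle\sigma,\tau\rangle$.

None of the coefficients above depends on the $h_i$. Choosing $N$ with $N!>n^{4M}$, we find a non-zero multilinear polynomial $g$ such that
$$x_1g(h_1,\dots,h_N)\otimes\zeta_1\otimes\dots\otimes\zeta_N\in I(\xi)\quad\text{for all }h_i\in H.$$
Let $\mathfrak a$ be the ideal of $KH$ generated by these values of $g$. By the stability properties of $I(\xi)$, it contains $x_1\mathfrak a\otimes I(\zeta)^{\otimes N}$. Since $KH/\mathfrak a$ is a PI-algebra, the quotient of $H$ by $H\cap(1+\mathfrak a)$ is virtually soluble, by Lemma \ref{known} $(iii)$. Intersect $H\cap(1+\mathfrak a)$ with the subgroup given by induction for $\zeta$.
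\end{proof}

Until the end of the proof of Proposition \ref{key}, let $G$ be an insoluble hereditarily just infinite pro-$p$ group with a law. The terms $G_j$ of its derived series are open and form a base of neighbourhoods of $1$. Let $T_j$ be a finite set of topological generators of $G_j$. Put $\Lambda=\Fp[[G]]$ and let $\Delta_j$ be the kernel of $\Lambda\to\Fp[G/G_j]$. Then
$$\Delta_j=\sum_{t\in T_j}\Lambda(t-1),\qquad\Delta_{j+1}\subseteq\Delta_j^2,\qquad\Lambda=\Fp[G]+\Delta_j.$$

\begin{rem}\label{open}
Suppose that a subgroup $H$ of $G$ has open closure and that $H/H_0$ is virtually soluble. Then $H_0\neq1$, so $H_0$ has open closure as well. Hence $H_0$ contains a finite set $T$ topologically generating an open subgroup, and $\sum_{t\in T}\Lambda(t-1)$ contains $\Delta_i$ for all large $i$.
\end{rem}

Fix a non-zero $\rho\in\Fp[G]$ and a non-zero multilinear polynomial $f$. An {\it admissible pair} $(A,L)$ consists of
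\begin{itemize}
\item an algebra $A$ with a homomorphism $G\to A^\times$ that has open kernel and sends $\rho$ to $0$;
\item a Lie subalgebra $L$ of $A$, invariant under conjugation by $G$, on which $f$ vanishes.
\end{itemize}
Conjugation makes $L$ a right $\Lambda$-module. We denote this action by a dot, so that $x\cdot(t-1)=x^t-x$.

\begin{pro}\label{key}
There is $j\geq1$ such that $(L\cdot\Delta_j)^j=0$ for every admissible pair $(A,L)$.
\end{pro}

\begin{proof}
Suppose not. Choose a counterexample for each $j$, and let $(A,L)$ be their Cartesian product.

\step{1}{A minimal relatively free algebra.}
Consider the algebra of all functions $L^{\mathbb N}\to A$. The group $G$ maps to its units, as constant functions, and $\rho$ maps to $0$. We call the coordinate functions $x_1,x_2,\dots$ {\it letters}. Let $\cL$ be the smallest $\Lambda$-invariant Lie algebra of $L$-valued functions containing the letters, and let $F$ be the algebra generated by $\cL$. Then $G$ normalizes $F$, and $f$ vanishes on $\cL$.

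Any map from the letters to $\cL$ extends, by composition of functions, to an endomorphism of $F$ commuting with $\Lambda$ on $\cL$. We call these endomorphisms {\it substitutions}, and ideals invariant under them {\it T-ideals}. Since $K$ is infinite, $F$ and its T-ideals are graded by the degrees in the letters.

Put $W_j=\cL\cdot\Delta_j$. A {\it generic element} of $W_j$ is a sum $\sum_{t\in T_j}x_t\cdot(t-1)$ in distinct new letters $x_t$. A substitution can send it to any element of $W_j$. Thus the T-ideal generated by $W_j^n$ is generated by one element, and it is non-zero by the choice of $(A,L)$. By Zorn's lemma there is a T-ideal $P$ that is maximal subject to containing no $W_j^n$. Let $R=F/P$. We use the same notation for elements of $F$ and their images in $R$. By construction:
\begin{enumerate}
\item[(a)] {\it All $W_j^n$ are non-zero in $R$, and every non-zero T-ideal of $R$ contains one of them. So a product of two non-zero T-ideals is non-zero.}
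\end{enumerate}

Let $\cL_k$ be the Lie subalgebra generated by $W_k$. It is $\Lambda$-invariant, because $\Lambda=\Fp[G]+\Delta_k$. We claim:
\begin{enumerate}
\item[(b)] {\it An element of $R$ killed by every substitution with values in $\cL_k$ is zero.}
\end{enumerate}
Indeed, such elements form a T-ideal. If it contained $W_j^n$, then $(W_k\cdot\Delta_j)^n=0$ in $R$. This contradicts (a), since $W_k\cdot\Delta_j\supseteq W_i$ for $i>j,k$.

We will often use that $R$ is spanned by substitution instances of products of new letters. Hence an equation holding for all values of an argument in $R$, or in $W_j$, keeps this property when a substitution is applied to its other entries.

\step{2}{There is $m$ with the following property. If $a_s,b_s\in R$ and, for some $j$, we have $\sum a_srb_s=0$ for all $r\in W_j^{\leq m}$, then the same holds for all $r\in R$.}
For $x,v\in\cL$ and $t\in G$ we have
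$$[x,v\cdot(t-1)]=[x,v]\cdot(t-1)-[x\cdot(t-1),v^t].$$
Taking $v\in W_k$ and $t\in T_k$, we get $[\cL,W_{k+1}]\subseteq W_k+W_k^2$. Therefore
\begin{equation}\label{two}
\cL_{k+1}\subseteq W_k+W_k^2.
\end{equation}

Let $c\leq3$ be maximal such that $\gamma_c(\cL)\neq0$ in $R$. By (a), the ideal generated by $\gamma_c(\cL)$ contains some $W_i^{m+1}$. So, for $t_s\in T_i$, the product of the elements $x_s\cdot(t_s-1)$, $1\leq s\leq m+1$, is a sum of products of homogeneous elements of $\cL$. Each of these products has total degree $m+1$ and a factor in $\gamma_c(\cL)$. That factor either lies in the centre $Z$ of $R$, together with all its substitution instances, or has degree at least $3$.

Now substitute elements of $W_{k+1}$ for the letters, where $k\geq i$. Factors of degree one go into $W_k$, and the others go into $W_k+W_k^2$ by \eqref{two}. It follows that $W_{k+2}^{m+1}\subseteq ZW_k^{\leq m}$ in $R$. Iterating, and using \eqref{two} again, we find for any $j,N$ an index $k$ with $\cL_k^N\subseteq ZW_j^{\leq m}$.

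Let $r$ be a product of $N$ new letters. Every substitution with values in this $\cL_k$ kills $\sum a_srb_s$. By (b) the sum is zero, and the claim follows.

\step{3}{$R$ has a non-zero nilpotent ideal.}
Assume that $R$ is semiprime. We first show that it is prime. Let $aRb=0$, let $\phi,\psi$ be substitutions, and for $\lambda\in K$ let $\phi_\lambda$ be the substitution equal to $(1-\lambda)\phi+\lambda\psi$ on the letters. Then $\phi_\lambda(a)R\phi_\lambda(b)=0$. Both factors are polynomial in $\lambda$, so a given prime ideal contains one of them for all $\lambda$. Hence $\phi(a)R\psi(b)=0$, and (a) yields $a=0$ or $b=0$. Let $C$ be the extended centroid of $R$.

For a letter $x$ and $l\in\cL$, let $\partial_{x,l}$ be the coefficient of $\lambda$ in the substitution $x\mapsto x+\lambda l$. It is a derivation of $R$. We need the following fact.
\begin{enumerate}
\item[(c)] {\it If $a\in R$ is homogeneous of positive degree in $x$, and $\partial_{x,x'}a=0$ for a new letter $x'$, then $a=0$.}
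\end{enumerate}
To see this, apply a substitution sending $x$ to $\sum\lambda_sl_s$, with multihomogeneous $l_s$, and expand in the $\lambda_s$. Terms of degree $1$ in some $\lambda_s$ vanish by hypothesis. Terms of degree at least $2$ in some $\lambda_s$ have no multilinear component. So the T-ideal generated by $a$ contains no non-zero multilinear element. Every $W_j^n$ contains one, and (c) follows from (a).

We now show that every $\partial_{x,l}$ vanishes on $C$. Let $c\in C$ and choose $a\neq0$ in $R$ with $b=ca\in R$. Let $x'$ be a new letter, $\partial=\partial_{x,x'}$ and $c'=\partial c$. The elements not involving $x'$ form a subalgebra $R_0\cong R$. As $R_0$ is prime, there are $r,r_s\in R_0$ with
$$a_1=ara\neq0,\qquad a_2=a_1r_1a_1\cdots r_{p-1}a_1\neq0.$$
The element $c'a_1=ar\,\partial b-br\,\partial a$ lies in $R$ and has degree $1$ in $x'$. Hence $(c')^pa_2$ lies in $R$ and has degree $p$ in $x'$. It is killed by $\partial_{x',x''}$, since derivations kill $p$-th powers in $C$. By (c), $c'=0$. Substituting $l$ for $x'$ in $ar\,\partial b=br\,\partial a$ gives $(\partial_{x,l}c)a_1=0$, as desired.

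For a finite set $S$ of letters, let $V_S\subseteq RC$ be the $C$-span of the products containing each letter of $S$ once and no other letter. The derivations $\partial_{x,l}$ are $C$-linear, and this has two consequences. First, the sum of the $V_S$ is direct, as the eigenvalues of the $\partial_{x,x}$ show. Second, a $C$-linear relation among the products spanning $V_S$ survives any substitution: use the derivations to pass to new letters, and then to replace these one at a time. In particular, $d_n=\dim_CV_S$ depends only on $n=|S|$, and $d_1=1$.

Let $\Omega$ be a set of $2n$ letters and let
$$\theta=\sum a_s\otimes b_s\in\bigoplus_{S\subset\Omega,\ |S|=n}V_S\otimes_CV_{\Omega\setminus S}\subseteq RC\otimes_CRC.$$
For $Q\subseteq\Omega$, let $\theta_Q\in V_\Omega$ be the image, under multiplication, of the sum of those components of $\theta$ for which $S\cap Q=\emptyset$. We claim that $\theta=0$ if $\theta_Q=0$ whenever $|Q|\leq m$.

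Take $l_1,\dots,l_k\in\cL$ with $k\leq m$. In $\sum a_sl_1\cdots l_kb_s$, move the $l_i$ to the right by the rule $lx=xl+[l,x]$. The resulting terms are indexed by maps $\psi\colon\{1,\dots,k\}\to\Omega\cup\{\infty\}$, recording the letter, if any, with which $l_i$ forms a commutator. Fix $\psi$ and let $Q$ be the set of letters in its image. The corresponding terms add up to a substitution instance of $\theta_Q$, followed by the product of the $l_i$ with $\psi(i)=\infty$. So the whole sum vanishes. After clearing the coefficients from $C$ by a non-zero ideal, Step 2 gives $\sum a_srb_s=0$ for all $r\in R$. The claim now follows from Lemma \ref{known} $(vi)$.

Comparing dimensions, we obtain
$$\binom{2n}{n}d_n^2\leq(2n+1)^md_{2n},\qquad\text{that is,}\qquad\frac{d_{2n}}{(2n)!}\geq\frac1{(2n+1)^m}\Big(\frac{d_n}{n!}\Big)^2.$$
Hence, whenever $n$ is a power of $2$,
$$\frac1n\log\frac{d_n}{n!}\geq-m\sum_{i\geq1}2^{-i}\log(2^i+1).$$
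The series converges, and this contradicts Lemma \ref{entire}.

\step{4}{There are $j$ and $z\in F$, equal to $1$ or without constant term, such that $RzR$ is not nilpotent and the maps $W_j\to R$, $y\mapsto zry$, with $r\in R$, form a thin family.}
The sum $\mathfrak N$ of the nilpotent ideals of $R$ is a non-zero T-ideal, so it contains some $W_j^n$. Take $n\geq1$ minimal for this $j$ and choose $z\in W_j^{n-1}$ outside $\mathfrak N$, with $z=1$ if $n=1$. For any $k,i$, let $\cA(k,i)$ be the family of maps
$$W_i\to R,\qquad y\mapsto z'y\qquad(z'\in zW_i^k).$$
If it is thin, it remains so when $i$ increases. We show by induction on $k$ that it is thin for large $i$. Applying this for $k\leq m$, we then obtain the claim from Lemma \ref{mixed} and Step 2, the latter being used in one position at a time.

For a generic $y\in W_j$ we have $(zyR)^N=0$ for some $N$. Linearizing in $y$ shows that the sum of all elements of $S_N$ is an identity of $\cA(0,j)$.

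Suppose now that some $\cA(k,j)$ is thin, with identity $\xi$. Fix $h\in G_j$ and, for $z'\in zW_j^k$ and $y,v\in W_j$, put
$$B_1(y,v)=z'yv-z'y^hv^h,\qquad B_2(y,v)=z'v^hy^h-z'vy.$$
By Lemma \ref{mixed}, the families $B_1(\,\cdot\,,v)$ and $B_2(y,\,\cdot\,)$ are thin. The sum $B_1+B_2$ is a member of $\cA(k,j)$ precomposed with the fixed map $y\otimes v\mapsto[v,y]\cdot(h-1)\in W_j$. So Lemma \ref{three} applies. Precomposing with $h^{-1}$, we conclude that the maps
$$y\mapsto z'v^hy-z'vy^{h^{-1}}$$
form a thin family $\cD_h$.

Apply Lemma \ref{exchange} to $\xi$ and $H=\langle T_j\rangle$. By Remark \ref{open}, there are a finite set $T\subseteq H_0$ and $i\geq j$ with
\begin{equation}\label{deep}
W_i\subseteq\sum_{t\in T}W_j\cdot(t-1).
\end{equation}
Write each of the finitely many tensors $x_1(t_1-1)\otimes\dots\otimes x_e(t_e-1)$, $t_s\in T$, as a sum of consequences of $\xi$. Only finitely many elements $h\in H$ occur in these consequences, so the corresponding $\cD_h$ span a thin family $\cD$.

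Choose a module homomorphism $X\to W_j$ and elements $z_s\in zW_j^k$, $r_s\in R$. To a tensor $v_1\otimes\dots\otimes v_e$ we associate the multilinear map
$$(y_1,\dots,y_e)\mapsto z_1v_1y_1r_1\cdots z_ev_ey_er_e.$$
In the map associated with a consequence, replace $z_sv^hy_s$ by $z_svy_s^{h^{-1}}$ in each position permuted by $\xi$. The result is zero, because $\xi$ is an identity of $\cA(k,j)$. Each term of the error has a factor from $\cD$.

In view of \eqref{deep}, every product $\alpha_1(y_1)r_1\cdots\alpha_e(y_e)r_e$ with $\alpha_s\in\cA(k+1,i)$ is therefore a sum of products of the same shape in which some linear map belongs to $\cD$. By Lemma \ref{mixed}, the test functions of $\cA(k+1,i)$ on $S_{eN}$ span a space of dimension at most $b^{eN}(eN)!/N!$. This is less than $(eN)!$ for large $N$, which completes the induction.

\step{5}{The contradiction.}
The ideals $Z_i=RzRW_iR$ are not nilpotent. For $z=1$ this is (a). Otherwise, suppose that $Z_i^N=0$. A substitution $\phi$ with values in $\cL_i$ satisfies $\phi(z)\in RW_iR$ and $(\phi(z)RW_iR)^N=0$, so it kills $(zR)^{2N}$. By (b), $RzR$ would be nilpotent.

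By Zorn's lemma, choose a collection of ideals of $F$ that is maximal with these properties: it contains $P$, it is closed under finite sums, and no member has an image in $R$ containing a power of some $Z_i$. Call a subset of $F$ {\it small} if it lies in a member of the collection, and call an ideal {\it large} if it is not small. If $I$ is large, then by maximality the image of $I+J$ contains a power of some $Z_i$, for some small ideal $J$. Hence products of large ideals are large. The ideals $FzF$ and $FW_iF$ are large.

Call a set $\Theta\subseteq F^{\otimes n}$ {\it negligible} if, for some large ideal $I$, the elements
$$\sum s_0a_1s_1\cdots a_ns_n\qquad\Big(\sum a_1\otimes\dots\otimes a_n\in\Theta,\quad s_0,\dots,s_n\in I\Big)$$
form a small set. This property is preserved by finite unions, spans and insertion of arbitrary factors. Let $H^*$ be the set of all $t\in G$ such that conjugation by $t^{\pm1}$ in any one position takes negligible sets to negligible sets. It is a subgroup. We show that its closure is open, by an elimination familiar from Kharchenko's theory of identities with automorphisms \cite{kh}.

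Let $u_1,\dots,u_\ell$ be the distinct elements in the support of $\rho$. A {\it relation} is a tuple $(r_k)\in F^\ell$ with $\sum u_kr_k=0$. Since $G$ normalizes $F$, the $k$-th entries of the relations supported in a set $S$ form an ideal $D_k(S)$ of $F$. Choose a minimal non-empty $S$ such that $D_k(S)$ is large for all $k\in S$. Such a set exists because $\rho$ gives a relation, and clearly $|S|\geq2$. Fix $\beta\in S$. By minimality, $J=D_\alpha(S\setminus\{\beta\})$ is small for some $\alpha\in S\setminus\{\beta\}$. If $(r_k)$ and $(r_k')$ are relations supported in $S$ and $a\in F$, then the elements
$$r_kar'_\beta-(r_\beta a)^{u_\beta^{-1}u_k}r'_k$$
form a relation supported in $S\setminus\{\beta\}$. So, with $t=u_\beta^{-1}u_\alpha\neq1$,
\begin{equation}\label{inner}
r_\alpha\,a\,r'_\beta\equiv r_\beta^t\,a^t\,r'_\alpha\pmod J.
\end{equation}
Here $r_\alpha$, $r'_\beta$ and $r'_\alpha$ run through large ideals. So does $r_\beta^t$, because \eqref{inner} gives $D_\alpha(S)D_\beta(S)\subseteq D_\beta(S)^t+J$. Suppose that $\Theta$ is negligible with respect to $I$. By \eqref{inner}, conjugation by $t$ in one position gives a set negligible with respect to $ID_\beta(S)^t\cap D_\alpha(S)I$. For $t^{-1}$, use $ID_\alpha(S)\cap D_\beta(S)I$. Thus $t\in H^*$.

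The same argument applies to every conjugate $\rho^g$. Hence $G$ is covered by the finitely many closed sets $\{g: t^g\in\overline{H^*}\}$, where $t=u_\beta^{-1}u_\alpha$ and $\alpha\neq\beta$. One of them contains a coset $gU$ of an open subgroup $U$. The $U$-conjugates of $t^g$ topologically generate a non-trivial subgroup $M\leq\overline{H^*}$, which is normal in the open subgroup $UM$. As $G$ is hereditarily just infinite, $M$ is open.

Choose a finitely generated $H\leq H^*$ with open closure, and let $\xi=\sum c_\sigma\sigma$ be an identity of the family in Step 4. The tensors $\sum c_\sigma y_{\sigma1}\otimes\dots\otimes y_{\sigma n}$, $y_s\in W_j$, form a negligible set, with $I=FzF$. Therefore the images of any one consequence of $\xi$, under all module homomorphisms $X\to W_j$, form a negligible set. Apply Lemma \ref{exchange} and choose $T$ and $i$ as in \eqref{deep}. It follows that $W_i^{\otimes e}$ is negligible. So $(IW_i)^eI$ is small for some large ideal $I$. But it is a product of large ideals, a contradiction.
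\end{proof}

\begin{lem}\label{powerful}
Let $G$ be a pro-$p$ group with a law and $E$ a closed normal subgroup. Suppose that $[N,E]\leq\Phi(N)$ for every closed normal subgroup $N$ of $G$ contained in $E$. If $\gamma_3(E)$ is finitely generated, then $E$ is soluble.
\end{lem}

\begin{proof}
Put $N=\gamma_3(E)$. Then $[N,E,E]\leq\Phi(\Phi(N))\leq N^{p^2}N'$, and so
$$N'\leq[N,E,E,E]\leq N^{p^2}[N',E].$$
Hence $N'\leq N^{p^2}$. By parts $(iv)$ and $(iii)$ of Lemma \ref{known}, $N$ has a dense virtually soluble subgroup. Being pro-$p$, it is soluble.
\end{proof}

\begin{thm}\label{ji}
A just infinite pro-$p$ group that satisfies a law is soluble.
\end{thm}

\begin{proof}
Let $G$ be a counterexample. By Lemma \ref{known} $(v)$ we may assume that $G$ is hereditarily just infinite. We first choose $\rho$ and $f$ for Proposition \ref{key}.

Let $v$ be a shortest non-trivial word vanishing on a non-empty open set of tuples from $G$. It is cyclically reduced, and we may assume that it involves the first variable. The zero sets of its proper non-empty subwords are nowhere dense. So there are a tuple $(g_1,g_2,\dots)$ at which none of these subwords vanishes, and an open normal subgroup $U$ with $v(g_1x,g_2,\dots)=1$ for all $x\in U$.

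Let $N\leq U$ be closed and normal in $G$. Expanding this equation for $x\in N$ modulo $\Phi(N)$, we see that $N/\Phi(N)$ is annihilated by an element $\rho=\sum\pm u_k$ independent of $N$, namely a Fox derivative of $v$. There is one $u_k$ for each occurrence of the first variable. It is the value of the suffix following that occurrence if the exponent is $1$, and of the suffix beginning with it if the exponent is $-1$. By our choices the $u_k$ are distinct, so $\rho\neq0$.

For $f$ we use the usual linearization of a law (compare \cite{wz}). Expand a law of $G$ under the Magnus embedding $y_i\mapsto1+Y_i$ over $\Fp$. Choose a monomial of least positive degree $k$ that occurs, and let $k_i$ be its degree in $Y_i$. Replacing each $y_i$ by a product of $k_i$ new variables gives a law in $k$ variables whose expansion has a non-zero multilinear part $f_0$ of degree $k$. Take the alternating sum over all ways of setting some of the variables equal to $1$. We get an element of the free group algebra that vanishes on $G$. Its expansion is $f_0$ plus longer monomials involving every variable. Put $f=f_0\,[Y_{k+1},Y_{k+2}]$.

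By Proposition \ref{key}, there is $m$ such that $(L\cdot\Delta_m)^m=0$ for all admissible pairs. Given $N\neq1$ as above, let $A$ be the image of $KG$ in the endomorphism algebra of the finite-dimensional space $K\otimes N/\Phi(N)$. Let $J_s$ be the ideal of $A$ generated by all $g-1$ with $g\in\gamma_s(G_m)$. It is nilpotent. The ideal $J_{s+1}$ is generated by the elements
$$[g,t]-1=g^{-1}(g^t-g),\qquad g\in\gamma_s(G_m),\quad t\in G_m.$$

We use two admissible pairs, noting that in each of them the algebra is spanned by products of elements of $G$ and that $L\cdot\Delta_m$ is $G$-invariant. In $A/J_{2s}$, the image of $\gamma_s(G_m)$ spans a commutative subalgebra $L$, and $L\cdot\Delta_m$ contains the above elements $g^t-g$. This gives
\begin{equation}\label{first}
J_{s+1}^m\subseteq J_{2s}.
\end{equation}
For the second pair we pass from $A$ to $\bigoplus_{i\geq0}J_s^i/J_s^{i+1}$, with $G$ mapped to degree zero. Let $L$ be spanned by the classes in degree $i\geq1$ of the elements $g-1\in J_s^i$, $g\in G$. It is a $G$-invariant Lie subalgebra on which $f_0$ vanishes, and $L\cdot\Delta_m$ contains the classes in degree one of the above elements $g^t-g$. Since the degree-zero component is spanned by $G$, this gives
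\begin{equation}\label{second}
J_{s+1}^m\subseteq J_s^{m+1}.
\end{equation}

Choose $s$ with $(m+1)^{s-1}>m^s$. Using \eqref{first} once and \eqref{second} $s-1$ times, we get
$$J_{s+1}^{m^s}\subseteq J_{2s}^{m^{s-1}}\subseteq J_{s+1}^{(m+1)^{s-1}}.$$
As $J_{s+1}$ is nilpotent, $J_{s+1}^{m^s}=0$. So the open subgroup $E=U\cap\gamma_{m^s}(\gamma_{s+1}(G_m))$, which does not depend on $N$, centralizes $N/\Phi(N)$. By Lemma \ref{powerful}, $E$ is soluble, and hence so is $G$. This contradiction proves the theorem.
\end{proof}

\begin{pro}\label{prop}
Let $G$ be a pro-$p$ group with a law. If $G$ is topologically generated by finitely many $n$-Engel elements, then $G$ is nilpotent.
\end{pro}

\begin{proof}
By Lemma \ref{known} $(i)$, every soluble continuous quotient of $G$ is nilpotent. Let $a_1,\dots,a_d$ be the generators, $q\geq n$ a power of $p$, and $E$ the closed normal subgroup generated by the $a_i^q$. For each closed normal subgroup $N$, the operator $a_i^q-1=(a_i-1)^q$ vanishes on $N/\Phi(N)$. Thus $[N,E]\leq\Phi(N)$.

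If $G/E$ were infinite, it would have a just infinite quotient. By Theorem \ref{ji}, this quotient would be nilpotent. Being generated by finitely many elements of finite order, it would be finite. So $E$ is open. Then $G/\Phi(\gamma_3(E))$ is soluble, hence nilpotent, and therefore $\gamma_3(E)$ is finitely generated. By Lemma \ref{powerful}, $G$ is soluble, and so it is nilpotent.
\end{proof}

We can now prove the results stated in the introduction. The last paragraph of the next proof follows the pattern of \cite{BSTT,STT}.

\begin{proof}[\bf Proof of Theorem \ref{law}]
Let $\Gamma$ be the largest group on generators $a_1,\dots,a_d$ that satisfies $u\equiv1$ and in which each $a_i$ is $n$-Engel. By Proposition \ref{prop}, all its pro-$p$ completions are nilpotent. Let the pro-$2$ completion have class less than $k$. Finitely generated torsion-free nilpotent groups are residually finite $2$-groups \cite[5.2.21]{Rob}, so $\gamma_k(\Gamma)/\gamma_{k+1}(\Gamma)$ is finite. For primes $p$ not dividing its order, the pro-$p$ completion also has class less than $k$. Hence a single number $c$ bounds the class of all finite nilpotent quotients of $\Gamma$. By residual finiteness, it bounds the class of all nilpotent quotients.

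Let $H$ be a locally graded quotient of $\Gamma$ and $D=\gamma_{c+1}(H)$. We must show that $D=1$, and we first check that $D$ is finitely generated. Let $X$ be the set of conjugates of the $a_i$ in $H/D$, and suppose that a proper subgroup $Y$ of $H/D$ is generated by elements of $X$. In a subnormal chain $Y=Y_0\lhd Y_1\lhd\dots\lhd H/D$, take the first term $Y_s$ containing some $b\in X\setminus Y$. Then $b$ normalizes $\langle X\cap Y_{s-1}\rangle=Y$. As $H/D$ satisfies the maximal condition, we obtain a series
$$D=H_0\lhd H_1\lhd\dots\lhd H_r=H,\qquad H_{i+1}=H_i\langle b_i\rangle,$$
in which every $b_i$ is an Engel element. If $H_{i+1}$ is finitely generated, then $H_{i+1}=\langle Q,b_i\rangle$ for a finitely generated $Q\leq H_i$. So $H_i=Q^{\langle b_i\rangle}(H_i\cap\langle b_i\rangle)$ is finitely generated, by Lemma \ref{known} $(ii)$. By downward induction, $D$ is finitely generated.

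If $D\neq1$, then $D$ has a proper subgroup of finite index, and therefore a proper characteristic subgroup $D_0$ of finite index. The group $H/D_0$ satisfies the maximal condition, so it is nilpotent by Lemma \ref{known} $(i)$. Its class is at most $c$, whence $D\leq D_0$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} and Corollary \ref{var}]
We may assume that $w$ is non-trivial. Then $u=[y,_nw]$, with $y$ a new variable, is non-trivial, and $u\equiv1$ says that all $w$-values are $n$-Engel. By Theorem \ref{law}, any $d$ values of $w$ in a locally graded group with this law generate a nilpotent subgroup. This proves Theorem \ref{main}.

If $G$ satisfies $u\equiv1$ and $w(G)$ is locally nilpotent, then Theorem \ref{law} applies to $w(G)$. So the class in Corollary \ref{var} is defined by $u\equiv1$ together with the laws saying that, for each $d$, any $d$ values of $w$ generate a subgroup of class at most $c(d,n,u)$.
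\end{proof}

\end{document}
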